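# Drude weights and diffusion in the $q$-boson model

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines the time-dependent correlation functions of the conserved charges of the $q$-boson model on large scales, up to and including the diffusive order. The results hold for every $q>1$ and for the phase model. They cover the Gibbs states at all temperatures, and all generalized Gibbs states built from finitely many local charges.

**1.** The Drude weights and the Euler-scale correlation functions are those predicted by Doyon and Spohn.

**2.** After subtraction of the Drude weight, the Green–Kubo integral converges in the Cesàro sense to the Onsager matrix conjectured by De Nardis, Bernard and Doyon. The limit is finite, and it is positive for every charge that is not a multiple of the particle number.

We assume neither local equilibrium, nor ergodicity, nor completeness of the charges. The proof rests on an operator identity obtained by differentiating Hall–Littlewood functions. It writes each current as the sum of a conserved charge, a time derivative, and a term quadratic in the fluctuations.

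## 0 Introduction

The $q$-boson model is an interacting gas on a one-dimensional lattice, introduced by N M Bogoliubov and R K Bullough [6]. Its Bethe eigenvectors are given by Hall–Littlewood functions [25]. In the thesis [26], M Wheeler described these eigenvectors using deformed fermions, and showed that their scalar products factorize when the lattice becomes infinite. The eventual purpose of such calculations is to reach correlation functions. Here we use the Hall–Littlewood structure of the infinite lattice to obtain dynamical correlation functions at positive density and temperature.

Consider the charge with eigenvalue $\sum_j h(\theta_j)$ on the Bethe state with rapidities $\theta_j$. Let $S(y,T)$ be the connected equilibrium correlation of its density, at distance $y$ and time $T$. Generalized hydrodynamics [5], [8] predicts that

$$\frac12\sum_y y^2\big(S(y,T)+S(y,-T)\big)=\mathfrak D(h)\,T^2+\mathfrak L(h)\,T+o(T) \tag{0.1}$$

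where the Drude weight $\mathfrak D$ and the Onsager form $\mathfrak L$ are

$$\mathfrak D(h)=\int\chi\,u^2\,|h^{\rm dr}|^2 \tag{0.2}$$

$$\mathfrak L(h)=\frac12\iint\chi(\theta)\chi(\theta')\,|u(\theta)-u(\theta')|\;\mathcal K(\theta,\theta')^2\left|\frac{h^{\rm dr}(\theta)}{1^{\rm dr}(\theta)}-\frac{h^{\rm dr}(\theta')}{1^{\rm dr}(\theta')}\right|^2 \tag{0.3}$$

All ingredients come from the thermodynamic Bethe Ansatz, and are defined in subsection 2.2. Formula (0.2) is due to B Doyon and H Spohn [16]. Formula (0.3) was found by J De Nardis, D Bernard and B Doyon [9] from a conjectural form factor expansion, and it has a kinetic interpretation [17].

The rigorous results available for general quantum chains are one-sided. Known charges give a lower bound on $\mathfrak D$ [20]. Equality requires projecting onto all conserved charges [13], and that space is not known explicitly. Products of two charges give lower bounds on $\mathfrak L$ [23], [14], and it was observed in [14], [21] that their formal contribution reproduces (0.3). These arguments do not show that $\mathfrak L$ is finite.

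More is known for classical systems. Both coefficients can be calculated for hard rods [24]. For the Toda lattice, A Aggarwal and M Nicoletti have established the equilibrium fluctuations of charges and currents [1], and the Euler limit [2]. We know of no proof of (0.3) in the literature for an interacting quantum model.

We prove (0.1)–(0.3) for the $q$-boson model. They follow from a stronger statement, theorem 2, which says that the non-conserved part of the current has, on large scales, the covariance of a space-time white noise of strength $\mathfrak L$.

The argument borrows several ideas. Our charge densities are lattice versions of those written by Doyon and F Hübner for the Lieb–Liniger gas [15], and equation (3.2) is related to their operator form of the scattering relation. Boost and bilocal operators are familiar from the deformation theory of spin chains [4]. The point splitting of a current–charge determinant is due to A B Zamolodchikov [28]. The expectation that pairs of ballistic modes account for diffusion comes from [14], [21]. The new ingredient is the exact identity of theorem 1, which shows that nothing else contributes.

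In section 1 we construct the densities and currents, with bounds that are polynomial in their range. Section 2 treats the generalized Gibbs states. Its methods are classical, but we include proofs because each site has infinitely many states. In section 3 we derive the identity for the currents, and in section 4 we use it to prove theorem 2. The transport coefficients are read off in section 5.

## 1 $q$-boson model

### 1.1 Space of states $\mathcal V$ and Hamiltonian $\mathcal H$

Fix $t=q^{-2}\in[0,1)$, where $t=0$ is the phase model and $t^0=1$. Write $[n]=(1-t^n)/(1-t)$ and $[n]!=[1]\cdots[n]$. Each site $y\in\mathbb Z$ carries an orthonormal basis $|n\rangle$, $n\ge0$, with operators

$$b_y|n\rangle=\sqrt{[n]}\,|n-1\rangle,\qquad \mathcal N_y|n\rangle=n|n\rangle$$

Thus $[b_y,b_y^\dagger]=t^{\mathcal N_y}$, and $b_y$ is bounded. The Hamiltonian is

$$\mathcal H=-\frac12\sum_y\big(b_{y+1}^\dagger b_y+b_y^\dagger b_{y+1}\big) \tag{1.1}$$

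It differs from that of [26] by the total particle number, which commutes with all of our observables.

Call $x\in\mathbb Z^N$ *ordered* if $x_1\le\dots\le x_N$. Let $\mathcal V_N$ be the space of finite linear combinations of the vectors $|x\rangle=b^\dagger_{x_1}\cdots b^\dagger_{x_N}|0\rangle$ with $x$ ordered, and let $\mathcal V=\bigoplus_N\mathcal V_N$. These vectors are orthogonal, with $\langle x|x\rangle=\prod_y[n_y]!$, where $n_y$ is the number of particles at $y$.

### 1.2 Local observables

A *local observable* of radius $R\ge1$ and degree $p\ge0$ is an operator $A$ which acts only on the sites $[-R,R]$, conserves the number of particles, and satisfies

$$|A|_p=\sup_N\,(1+N)^{-p}\,\|A\|_{\mathcal V_N}<\infty$$

Degree zero means that $A$ is bounded, and $|AB|_{p+p'}\le|A|_p|B|_{p'}$. We write $A(y)$ for the translate of $A$ by $y$ sites. The time derivative $\delta A=\mathrm i[\mathcal H,A]$ has radius $R+1$, and $|\delta A|_p\le CR|A|_p$. The letter $C$ denotes constants which may change from line to line.

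**Lemma 1.** Let $E$ be a local observable of radius $R$ which annihilates the vacuum, and suppose that $\sum_yE(y)=0$ on $\mathcal V$. Then $A=\sum_{y\ge0}E(y)$ is local of radius $R$, with $|A|_p\le(2R+1)|E|_p$ and $E=A-A(1)$.

*Proof.* The operator $A$ acts trivially to the left of $-R$. Since $A=-\sum_{y<0}E(y)$, it also acts trivially to the right of $R$. On configurations inside $[-R,R]$, only the terms $0\le y\le2R$ contribute. $\square$

### 1.3 Hall–Littlewood functions

For a Laurent polynomial $F$ in $z_1,\dots,z_N$ define

$$\mathcal SF=\sum_{\tau\in S_N}\tau(cF),\qquad c=\prod_{i<j}\frac{z_j-tz_i}{z_j-z_i} \tag{1.2}$$

and put $\Psi_x=\mathcal Sz^x$ for ordered $x$. On the unit circle we write $z=e^{-\mathrm i\theta}$, $\theta\in\mathbb T$. Integrals over $\mathbb T$ are always taken with respect to $d\theta/2\pi$. We use the following standard facts, from chapter III of [19] and from [11].

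**(H1)** For any interval $X\subseteq\mathbb Z$, the $\Psi_x$ with $x\in X^N$ form a basis of the symmetric Laurent polynomials whose exponents lie in $X$. This space contains $\mathcal Sz^\alpha$ for every $\alpha\in X^N$, ordered or not, because $c$ stays bounded when one variable tends to $0$ or $\infty$.

**(H2)** The map $|x\rangle\mapsto\Psi_x$ is an isometry into $L^2(\mathbb T^N)$ with weight $|c|^{-2}/N!$.

**(H3)** The elementary symmetric functions act by the Pieri rule
$$e_l\Psi_x=\sum\prod_y\frac{[n_y]!}{[l_y]!\,[n_y-l_y]!}\;\Psi_{x'}$$
The sum is over $0\le l_y\le n_y$ with $\sum_y l_y=l$, and $x'$ is obtained by moving $l_y$ particles from each site $y$ to $y+1$.

We identify $|x\rangle$ with $\Psi_x$. Multiplication by $p_k=\sum_jz_j^k$ then has norm at most $N$, and its adjoint is $p_{-k}$. By (H3), $\mathcal H=-\frac12(p_1+p_{-1})=-\sum_j\cos\theta_j$.

### 1.4 Shift operators

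Define $D_j^k\Psi_x=\mathcal S(z_j^kz^x)$ for ordered $x$, so that $\sum_jD_j^k=p_k$.

**Lemma 2.** The shift operators have the following properties.

(a) If an interval $X$ contains $x_j$ and $x_j+k$, then $D_j^k$ acts on the particles in $X$ as though the others were absent. It keeps them in $X$, and leaves the others in place.

(b) If $k\ge0$, the same is true of the particles $j,\dots,N$ and the interval $[x_j,\infty)$. Moreover $\mathcal S(z_i^lz_j^kz^x)=D_i^lD_j^k\Psi_x$ for all $i<j$ and $l\in\mathbb Z$. The mirror statements hold if $k\le0$.

(c) $\|D_j^k\|_{\mathcal V_N}\le CN$, where $C$ depends only on $t$.

*Proof.* Take a block of consecutive indices. The product $c$ is the corresponding product for the block, times a function symmetric in the variables of the block. We may therefore evaluate $\mathcal Sz^\alpha$ by first applying the symmetrizer of the block, expanding the result in the functions $\Psi_{x'}$, and replacing each $\Psi_{x'}$ by the monomial $z^{x'}$. Do this for the particles in $X$, or for the particles $j,\dots,N$. By (H1), every resulting monomial in all $N$ variables is ordered. A factor $z_i^l$ outside the block is unaffected. This proves (a) and (b).

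For (c), let $k\ge0$ and split $x=(x',x'')$ before the particle $j$. The map $\Psi_x\mapsto\Psi_{x'}\otimes\Psi_{x''}$ preserves orthogonality. It changes squared norms by a single $t$-binomial coefficient, which lies between $1$ and $\prod_{l\ge1}(1-t^l)^{-1}$. By (b), it carries $\sum_{i\ge j}D_i^k$ to $1\otimes p_k$. This sum therefore has norm at most $CN$, and $D_j^k$ is a difference of two such sums. The case $k<0$ is the mirror image. $\square$

### 1.5 Charge densities and currents

Define $\mathsf q_k=\sum_jD_j^k\,\mathbf 1(x_j=0)$. Then $\sum_y\mathsf q_k(y)=p_k$. For example, $\mathsf q_0=\mathcal N_0$ and $\mathsf q_{\pm1}=b_{\pm1}^\dagger b_0$.

**Lemma 3.** The operator $\mathsf q_k$ is local of radius $|k|+1$, satisfies $|\mathsf q_k|_2\le C$, and is bounded if $k\ne0$. There is a bounded local observable $\mathsf j_k$ of radius $|k|+2$, annihilating the vacuum, such that

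$$\delta\mathsf q_k=\mathsf j_k-\mathsf j_k(1),\qquad|\mathsf j_k|_2\le C(1+|k|)^2 \tag{1.3}$$

The constant $C$ does not depend on $k$.

*Proof.* Locality and the bound on $|\mathsf q_k|_2$ follow from lemma 2. Let $k>0$, so that $\mathsf q_k$ acts on the sites $[0,k]$. On configurations in $[0,k]$, it is the difference between $p_k$ acting on all particles and $p_k$ acting on those in $[1,k]$. On configurations in a fixed finite interval, (H3) writes $e_l$ as a finite sum of weighted shifts, bounded uniformly in $N$. Newton's identities give the same conclusion for $p_k$. Hence $\mathsf q_k$ is bounded, and the case $k<0$ is similar.

Since $\delta\mathcal N_0$ is also bounded and $[\mathcal H,p_k]=0$, lemma 1 applied to $\delta\mathsf q_k$ gives $\mathsf j_k$ for all $k$. $\square$

## 2 Generalized Gibbs states

### 2.1 Bethe equations on a ring

Fix a real trigonometric polynomial $w=\sum_kw_kz^k$ with $w_0>0$. On a ring of $M$ sites, with $M$ large compared with $|k|$, put $Q_k=\sum_y\mathsf q_k(y)$. Lemma 1, applied to $\mathsf q_k^*-\mathsf q_{-k}$, shows that $Q_k^*=Q_{-k}$. Define

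$$W=\sum_kw_kQ_k,\qquad\omega_M(A)=\frac{\operatorname{Tr}e^{-W}A}{\operatorname{Tr}e^{-W}} \tag{2.1}$$

We have $W=w_0\sum_y\mathcal N_y+U$, where $U$ is the sum of the translates of a bounded, self-adjoint local observable. The condition $w_0>0$ is therefore exactly what makes the trace finite. The Gibbs states at inverse temperature $\beta$ correspond to $w=w_0-\beta\cos\theta$.

The scattering kernel and scattering phase are

$$K(\theta)=\sum_{l\in\mathbb Z}t^{|l|}z^l=\frac{1-t^2}{1-2t\cos\theta+t^2},\qquad\phi(\theta)=\int_0^\theta K(\theta')\,d\theta'$$

Let $\mathfrak B_N$ be the collection of $N$-element subsets of the unit circle which solve the Bethe equations

$$z_j^M=\prod_{i\ne j}\frac{tz_j-z_i}{z_j-tz_i} \tag{2.2}$$

The next lemma is a form of the completeness theorem of [10], [18].

**Lemma 4.** On the $N$-particle space of the ring, the $Q_k$ are simultaneously diagonalizable. They have one eigenvector for each element of $\mathfrak B_N$, with eigenvalues $p_k(z_1,\dots,z_N)$.

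*Proof.* The logarithmic form of (2.2) is

$$Z(\theta_j)=I_j\in\mathbb Z+\tfrac{N-1}2,\qquad 2\pi Z(\theta)=M\theta+\sum_i\phi(\theta-\theta_i) \tag{2.3}$$

The map $(\theta_j)\mapsto(2\pi I_j)$ is the gradient of a function whose Hessian is at least $M$. It is thus a bijection of $\mathbb R^N$, and its inverse has Lipschitz constant $1/M$. The function $Z$ is increasing, and gains $M+N$ over a period. So $\theta_1<\dots<\theta_N<\theta_1+2\pi$ if and only if $I_1<\dots<I_N<I_1+M+N$.

We count these solutions subject to $0\le\sum_jI_j<MN$. Each of the $\binom{M+N-1}{N-1}$ choices of gaps between the $I_j$ gives $M$ of them. The relabelling $(\theta_2,\dots,\theta_N,\theta_1+2\pi)$ raises $\sum_jI_j$ by $M$, so each element of $\mathfrak B_N$ is counted $N$ times. Therefore $|\mathfrak B_N|=\binom{M+N-1}N$, which is the dimension of the $N$-particle space.

Comparing terms in (1.2), we see that on $\mathfrak B_N$

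$$\mathcal Sz^{(\alpha_1,\dots,\alpha_N)}=\mathcal Sz^{(\alpha_2,\dots,\alpha_N,\alpha_1+M)}\qquad\text{for all }\alpha\in\mathbb Z^N \tag{2.4}$$

Send the ring configuration with positions $x\in[0,M)^N$ to the restriction of $\Psi_x$ to $\mathfrak B_N$. Symmetric polynomials restrict to all functions on $\mathfrak B_N$. If $x_1\ge0$ and $x_N\ge M$, then (2.4) replaces $\Psi_x$ by a symmetric polynomial of lower degree. Our map is therefore onto, and by counting it is bijective.

Finally, (2.4) allows us to cut the ring at any point. To evaluate $\mathcal S(z_j^kz^x)$, cut it far from $x_j$ and apply lemma 2(a). Summing over $j$ shows that $Q_k$ is carried to multiplication by $p_k$. $\square$

### 2.2 Thermodynamic Bethe Ansatz

We also write $K$ for convolution with $K(\theta)$, so that $Kz^l=t^{|l|}z^l$. Consider the equation

$$\varepsilon=w-K\lambda,\qquad\lambda=\log(1+e^{-\varepsilon}) \tag{2.5}$$

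Its right hand side is order preserving in $\varepsilon$. For large $a$, the function $\varepsilon_a=\sum_{k\ne0}w_kz^k/(1-t^{|k|})-a$ is mapped to $\varepsilon_a+w_0-K\log(1+e^{\varepsilon_a})\ge\varepsilon_a$. On the set $\{\varepsilon\ge\varepsilon_a\}$ the map is a contraction in the uniform norm. Hence (2.5) has a unique continuous solution. It is real analytic in $\theta$, and smooth in $w$ by the implicit function theorem.

Put $n=(1+e^\varepsilon)^{-1}$ and $v=\sin\theta$, and define

$$h^{\rm dr}=(1-Kn)^{-1}h,\qquad\rho=n\,1^{\rm dr},\qquad\chi=\rho\,(1-n),\qquad u=\frac{v^{\rm dr}}{1^{\rm dr}} \tag{2.6}$$

Since $\sup n<1$, dressing is an automorphism of $C^\infty(\mathbb T)$. It satisfies $1^{\rm dr}=1+K\rho$ and $\int n\,g\,h^{\rm dr}=\int n\,g^{\rm dr}h$. Let $\mathcal K(\theta,\theta')>0$ be the kernel of the symmetric operator $(1-Kn)^{-1}K$. Finally, define the operator $\mathsf A$ on $C^\infty(\mathbb T)$ by

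$$(\mathsf Ah)^{\rm dr}=u\,h^{\rm dr}$$

The following is the analogue of the Yang–Yang formula [27], which was proved for the Bose gas in [12].

**Lemma 5.** As $M\to\infty$, $M^{-1}\log\operatorname{Tr}e^{-W}$ tends to $P(w)=\int\lambda$.

*Proof.* **Step 1. (Upper bound.)** Since $\|U\|\le CM$ and $w_0>0$, the sectors with $N>C_1M$ contribute at most $1$ to the trace, for a suitable $C_1$. Let $N\le C_1M$, and take a solution of (2.3) with all $\theta_j\in[0,2\pi)$. There are $M+N$ points $\vartheta\in[0,2\pi)$ at which $Z(\vartheta)\in\mathbb Z+\frac{N-1}2$, and $N$ of them are occupied by roots. Comparing a sum with an integral,

$$\sum_\vartheta\lambda(\vartheta)=\int_0^{2\pi}\lambda\,dZ+O(1)=MP+\sum_j(K\lambda)(\theta_j)+O(1)$$

By (2.5), it follows that

$$e^{-\sum_jw(\theta_j)}=e^{MP+O(1)}\prod_{\vartheta\ \rm occupied}n(\vartheta)\prod_{\vartheta\ \rm empty}\big(1-n(\vartheta)\big)$$

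Round each $\vartheta$ down to a multiple of $2\pi/R$, which changes the product by a factor $e^{O(M/R)}$. For fixed $R$ there are only polynomially many choices of $N$, of the rounded sequence, and of the value of $Z$ at the first $\vartheta$. Given these data, a solution is determined by its pattern of occupied points, and the rounded products sum to at most $1$. Letting $M\to\infty$ and then $R\to\infty$ gives the upper bound.

**Step 2. (Lower bound.)** Let $N=\lfloor M\int\rho\rfloor$, and put

$$2\pi\zeta(\theta)=\theta+\int_0^{2\pi}\phi(\theta-\theta')\rho(\theta')\frac{d\theta'}{2\pi}$$

so that $2\pi\zeta'=1^{\rm dr}$. Take the first $M+N$ labels $I\in\mathbb Z+\frac{N-1}2$ above $M\zeta(0)$, and set $\vartheta_I=\zeta^{-1}(I/M)$. Occupy the labels independently, with probabilities $n(\vartheta_I)$.

With probability tending to $1$, the number of occupied labels in every initial segment is within $M^{2/3}$ of its mean. Change each such pattern in $O(M^{2/3})$ places, so that exactly $N$ labels are occupied. We obtain a family of patterns of total probability $e^{-o(M)}$, on which $M^{-1}\sum_j\delta_{\vartheta_{I_j}}$ converges uniformly to $\rho\,d\theta/2\pi$. Each pattern in the family has probability

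$$\exp\Big(-M\int(\varepsilon\rho+\lambda1^{\rm dr})+o(M)\Big)=\exp\Big(-MP-M\int w\rho+o(M)\Big)$$

The points $\vartheta_{I_j}$ solve each equation (2.3) with error $o(M)$. The exact roots therefore satisfy $\sum_j|\theta_j-\vartheta_{I_j}|^2=o(M)$, whence $\sum_jw(\theta_j)=M\int w\rho+o(M)$. An element of $\mathfrak B_N$ arises from at most polynomially many patterns, since its labellings have distinct values of $\sum_jI_j$. The trace is thus at least $e^{MP-o(M)}$. $\square$

### 2.3 Exponential clustering

We adapt the transfer operator method of H Araki [3], using a coupling argument in place of compactness.

**Lemma 6.** There are constants $C,\gamma>0$, independent of $M$ and locally uniform among $w$ of bounded degree, with the following properties.

(a) If $A$ is supported on an arc and $B$ at distance at least $d$ from that arc, then $|\omega_M(AB)-\omega_M(A)\omega_M(B)|\le Ce^{-\gamma d}\|A\|\|B\|$.

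(b) The probability that $\mathcal N_y=l$ is at most $Ce^{-w_0l}$.

(c) For every bounded local observable, $\omega(A)=\lim_{M\to\infty}\omega_M(A)$ exists.

*Proof.* **Step 1.** Group the sites into blocks of bounded size, according to their distance from the centre of the arc. This folds the ring into a chain $0,\dots,L-1$, on which $U$ is a sum of nearest neighbour bonds. Each bond conserves particle number and has norm at most some constant $J$. Let $U_{ac}$ be the sum of the bonds inside $[a,c)$, and let $W_{ac}$ be $U_{ac}$ plus $w_0$ times the number of particles in $[a,c)$. For $a<c<c'$ we have

$$e^{-W_{ac'}/2}=G(a,c,c')\,e^{-W_{ac}/2}e^{-W_{cc'}/2},\qquad G(a,c,c')=e^{-U_{ac'}/2}e^{(U_{ac}+U_{cc'})/2} \tag{2.7}$$

We claim that $\|G^{\pm1}\|\le C$, and that $G$ changes by at most $Ce^{-2\ell}$ when $[a,c')$ is altered only at distances greater than $\ell$ from $c$.

To see this, let $V$ be the bond at the cut and $U'=U_{ac}+U_{cc'}$. Expand $e^{-sU'}Ve^{sU'}$ in iterated commutators with single bonds. If the support so far consists of $i$ bonds, the next bond is one of these or one of their two neighbours. The terms in which the support grows $g$ times therefore have total norm at most $Je^{2Js}\big(2e^{2Js}-2\big)^g/g!$. Now $G$ is the value at $s=\frac12$ of the solution of $G'(s)=-G(s)e^{-sU'}Ve^{sU'}$ with $G(0)=1$, so Gronwall's inequality proves the claim.

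By (2.7), deleting a bond changes $e^{-W}$ by at most a constant factor in the operator order. Deleting the bonds which touch one block proves (b).

**Step 2.** For a bounded operator $A$ on $[a,L)$ put

$$\mu_a(A)=\operatorname{Tr}e^{-W_{aL}}A,\qquad\mathcal T_{ac}A=\operatorname{Tr}_{[a,c)}\big(V_{ac}^*AV_{ac}\big),\qquad V_{ac}=G(a,c,L)e^{-W_{ac}/2}$$

By (2.7), $\mu_c\mathcal T_{ac}=\mu_a$ and $V_{ac}V_{cc'}=V_{ac'}$, so $\mathcal T_{cc'}\mathcal T_{ac}=\mathcal T_{ac'}$. Up to the scalar $\operatorname{Tr}e^{-W_{ac}}$, the operator $\mathcal T_{ac}A$ equals $\varphi(G^*AG)$. Here $G=G(a,c,L)$, and $\varphi$ is the partial expectation in the Gibbs state of $[a,c)$.

Let $d_\ell(A)$ be the distance from $A$ to the operators supported on the first $\ell$ sites of $[a,L)$. Put $\|A\|_*=\max\big(\|A\|,\sup_{\ell\ge1}e^\ell d_\ell(A)\big)$. Let $\mathcal C(\Omega)$ be the set of self-adjoint $A$ with $\|A\|_*\le\Omega\min A$, where $\min A$ is the bottom of the spectrum. We claim that if $\Omega$ is large, and then $\ell_0$ is large, $\mathcal T_{a,a+2\ell_0}$ maps $\mathcal C(2\Omega)$ into $\mathcal C(\Omega)$.

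Let $A\in\mathcal C(2\Omega)$ with $\min A=1$, and $c=a+2\ell_0$. A partial expectation of $A$ gives $A'\ge1$ supported on $[a,a+\ell_0)$, with $\|A-A'\|\le4\Omega e^{-\ell_0}$. It commutes with $G'=G(a+\ell_0,c,L)$, and so

$$\varphi(G'^*A'G')=\varphi(A')\,\varphi'(G'^*G')$$

where $\varphi'$ is the partial expectation in the state $\varphi(A'^{1/2}\cdot A'^{1/2})/\varphi(A')$. We have $\varphi(A')\ge1$. By step 1, the last factor has minimum at least $1/C$ and norm $\|\cdot\|_*$ at most $C$.

The error $E=\varphi(G^*AG-G'^*A'G')$ obeys $\|E\|\le C\Omega e^{-\ell_0}$ and $d_\ell(E)\le C\Omega(e^{-2\ell_0-\ell}+e^{-2\ell})$. Using the first bound for $\ell\le\ell_0/2$ and the second otherwise, we get $\|E\|_*\le C\Omega e^{-\ell_0/2}$. The claim follows.

**Step 3.** Let $A_1,A_2\in\mathcal C(\Omega)$ satisfy $\mu_a(A_1)=\mu_a(A_2)=m\,\mu_a(1)$. Then $m/\Omega\le A_i\le m\Omega$, so both $A_i-m/2\Omega$ lie in $\mathcal C(2\Omega)$. This subtraction leaves their difference unchanged, and multiplies their common value of $\mu_a$ by $1-1/2\Omega$. Apply step 2 and repeat. For $c=a+2g\ell_0$ we obtain

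$$\mu_c(1)\,\|\mathcal T_{ac}(A_1-A_2)\|\le2\Omega\,(1-1/2\Omega)^g\,\mu_a(A_1) \tag{2.8}$$

To prove (a), we may assume that $1\le A\le2$ is supported on $[0,a)$, and that $B$ has norm $1$ and is supported on $[a+d,L)$ with $d$ large. By step 1, $A_1=\mathcal T_{0a}A$ and $A_2=\omega_M(A)\mathcal T_{0a}1$ lie in $\mathcal C(\Omega)$ if $\Omega$ is large. Their common value of $\mu_a$ is at most $2\mu_0(1)$.

Choose $c=a+2g\ell_0$ close to $a+d/2$, and put $A_0=A-\omega_M(A)$. Step 1 gives $\|[G(0,c,L),B]\|\le Ce^{-d/2}$ and $\mu_c(1)\operatorname{Tr}e^{-W_{0c}}\le C\mu_0(1)$. Hence

$$\mu_0(A_0B)=\mu_c\big((\mathcal T_{0c}A_0)B\big)+O(e^{-d/2})\,\mu_0(1)$$

and (2.8) proves (a).

For (c), let $\omega'$ be the Gibbs state of the chain with the bond at $c$ deleted. Then $\omega_M(A)=\omega'(G^*AG)/\omega'(G^*G)$. The proof of (a) applies to $\omega'$, and $G$ is localized near $c$. Thus $\omega_M(A)-\omega'(A)$ is exponentially small in $c$. Since $\omega'(A)$ does not depend on $M$ once $M$ is large, the sequence $\omega_M(A)$ is Cauchy. $\square$

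### 2.4 The state on an infinite lattice

By lemma 6(b), the convergence to $\omega$ extends to all local observables. The state $\omega$ is translation invariant. It satisfies $\omega(\delta A)=0$, since the Hamiltonian of the ring commutes with $W$. We write $\omega(A_1;\dots;A_g)$ for connected correlations, with the factors kept in order. For $h=\sum_kh_kz^k$ we put $\mathsf q[h]=\sum_kh_k\mathsf q_k$ and $\mathsf j[h]=\sum_kh_k\mathsf j_k$.

**Lemma 7.** For local observables of radius $R$ and degree $p$, and for every $m$,

$$\big|\omega\big(A_1(y_1);\dots;A_g(y_g)\big)\big|\le C_{g,p,m}\,R^{gp}\,(1+d/R)^{-m}\prod_i|A_i|_p \tag{2.9}$$

where $d=\max_i|y_i-y_1|$. The same bound holds for $\omega_M$, uniformly in $M$. Furthermore, for trigonometric polynomials $h,h_1,h_2$,

$$\omega(\mathsf q[h])=\int\rho\,h,\qquad\sum_y\omega\big(\mathsf q[h_1]^*;\mathsf q[h_2](y)\big)=\int\chi\,\overline{h_1^{\rm dr}}\,h_2^{\rm dr} \tag{2.10}$$

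*Proof.* Normalize $|A_i|_p=1$. A product of some of the $A_i(y_i)$ commutes with the number $N'$ of particles in its support, and is bounded by $(1+N')^{gp}$. By lemma 6(b), $\omega(N'^m)\le C_mR^m$ for all $m$. This proves (2.9) when $d\le4gR$.

Otherwise the observables split into two groups, one inside an arc and the other at distance at least $d/2g$ from it. In each group, truncate the products to $N'\le d$. By Markov's inequality this changes moments by at most $C_mR^{gp}(R/d)^m$. By lemma 6(a), the truncated moments factorize up to $C(1+d)^{gp}e^{-\gamma d/2g}$. A connected correlation vanishes when the groups factorize exactly, so (2.9) follows.

For real $h$, consider $M^{-1}\log\operatorname{Tr}e^{-W}$ with $w$ replaced by $w+sh$. The charges commute, so its derivatives in $s$ are, up to sign, the cumulants of $\sum_kh_kQ_k$ divided by $M$. The third derivative is uniformly bounded near $s=0$, by (2.9). The first two therefore converge to the derivatives of $P(w+sh)$.

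Differentiating (2.5) gives $\dot\varepsilon=h^{\rm dr}$ and $\ddot\varepsilon=-(1-Kn)^{-1}K\big[n(1-n)\dot\varepsilon^2\big]$. Hence

$$\dot P=-\int n\dot\varepsilon=-\int\rho h,\qquad\ddot P=\int\big(n(1-n)\dot\varepsilon^2-n\ddot\varepsilon\big)=\int\chi\,(h^{\rm dr})^2$$

Dominated convergence and polarization give (2.10). $\square$

### 2.5 The Hilbert spaces $\mathfrak H_\kappa$

A *quasi-local observable* is a series $\sum_\nu A_\nu$ of local observables of a common degree $p$ and radii $R_\nu$, such that $\sum_\nu R_\nu^m|A_\nu|_p<\infty$ for all $m$. By (2.9), connected correlations extend to quasi-local observables, and decay faster than any power of the distance. By lemma 3, $\mathsf q[h]$ and $\mathsf j[h]$ are quasi-local for every $h\in C^\infty(\mathbb T)$, and (2.10) remains valid. Whenever a constant below depends on a smooth function, it is controlled by a $C^m$ norm of that function and the size of its support.

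For a wave number $\kappa$, define the non-negative form

$$\langle A,B\rangle_\kappa=\sum_ye^{\mathrm i\kappa y}\,\omega\big(A^*;B(y)\big) \tag{2.11}$$

Let $\mathfrak H_\kappa$ be the resulting Hilbert space, with norm $\|\cdot\|_\kappa$, as in [24], [13]. In $\mathfrak H_\kappa$, constants vanish and $A(1)=e^{-\mathrm i\kappa}A$.

Let $\alpha_s$ be the Heisenberg evolution generated by (1.1). For bounded $A$ of radius $R$, the Lieb–Robinson bound states that $\alpha_sA$ is within $C\|A\|e^{C|s|-\ell}$ of the evolution of $A$ inside $[-R-\ell,R+\ell]$. It holds for bounded interactions on sites of any dimension [22]. Hence $\alpha_s$ preserves the quasi-local observables of degree zero. It also preserves $\omega$ and the form (2.11).

A local observable $A$ of degree $p$ is the limit, in the norm $|\cdot|_{p+1}$, of its truncations to bounded particle number. The time derivatives of these truncations converge to $\delta A$ in the same norm. It follows that $\alpha_s$ extends to a unitary group on $\mathfrak H_\kappa$, with

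$$\frac d{ds}\alpha_sA=\alpha_s\delta A\qquad\text{for every quasi-local }A \tag{2.12}$$

The next lemma transfers identities from finitely many particles to positive density.

**Lemma 8.** Let $E$ be a quasi-local observable whose terms annihilate the vacuum. If $\sum_yE(y)=0$ on $\mathcal V$, then $\omega(E)=0$ and $\|E\|_0=0$.

*Proof.* Let $\omega^X$ be the restriction of $\omega$ to a finite interval $X$, tensored with the vacuum outside $X$. This state is a mixture of vectors of $\mathcal V$, so the mean and variance of $\sum_yE(y)$ vanish in it. It inherits lemma 6(a),(b), and hence (2.9).

A term $E_\nu(y)$ contributes only when $y$ is within $R_\nu$ of $X$, and $\omega^X$ agrees with $\omega$ inside $X$. Divide the mean and variance by $|X|$, and let $X$ increase to $\mathbb Z$. By dominated convergence, the limits are $\omega(E)$ and $\|E\|_0^2$. $\square$

## 3 An identity for the currents

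### 3.1 Bilocal operators

Let $\sigma(r)=\frac12$ for $r\ge1$, and $\sigma(r)=-\frac12$ for $r\le0$. Define operators on $\mathcal V$ by

$$B_{kl}\Psi_x=\frac12\sum_{i\ne j}\operatorname{sgn}(j-i)\;\mathcal S(z_j^kz_i^lz^x)$$

**Lemma 9.** There are local observables $\mathsf r_{kl}$ of radius $|k|+|l|+1$, annihilating the vacuum and with $|\mathsf r_{kl}|_4\le C$, such that

$$B_{kl}=\sum_{y,y'}\sigma(y-y')\,\mathsf q_k(y)\,\mathsf q_l(y')+\sum_y\mathsf r_{kl}(y) \tag{3.1}$$

*Proof.* Let $l\ge0$. Writing $\frac12\operatorname{sgn}(j-i)=\frac12-\mathbf 1(j<i)$ and using lemma 2(b), we have

$$B_{kl}=\tfrac12(p_kp_l-p_{k+l})-\sum_{j<i}D_j^kD_i^l$$

Suppose that $x_i=y'$. After $D_i^l$ has acted, the particles strictly to the left of $y'$ are the same as before. Therefore

$$\sum_{j<i}D_j^kD_i^l=\sum_{y<y'}\mathsf q_k(y)\mathsf q_l(y')+\sum_y\mathsf d(y),\qquad\mathsf d=\sum_{j<i}D_j^kD_i^l\,\mathbf 1(x_i=x_j=0)$$

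This gives (3.1) with $\mathsf r_{kl}=\mathsf q_k\mathsf q_l-\frac12\mathsf q_{k+l}-\mathsf d$.

For $l<0$ we write $\frac12\operatorname{sgn}(j-i)=\mathbf 1(j>i)-\frac12$. The mirror argument gives $\mathsf r_{kl}=\frac12\mathsf q_{k+l}+\mathsf d'$, where $\mathsf d'$ is the corresponding sum over $j>i$. The radius and norm follow from lemma 2. $\square$

### 3.2 Decomposition of the currents

Write $\widehat A=A-\omega(A)$. For a smooth function $\Gamma(\theta,\theta')=\sum_{k,l}\Gamma_{kl}z^kz'^l$, and for $h\in C^\infty(\mathbb T)$, define the quasi-local observables

$$\mathsf O[\Gamma]=\sum_{k,l}\Gamma_{kl}\Big(\widehat{\mathsf j}_k(1)\,\widehat{\mathsf q}_l-\widehat{\mathsf q}_k\,\widehat{\mathsf j}_l\Big),\qquad\mathsf r[\Gamma]=\sum_{k,l}\Gamma_{kl}\,\mathsf r_{kl},\qquad\tilde{\mathsf j}[h]=\mathsf j[h]-\mathsf q[\mathsf Ah]$$

**Theorem 1.** Let $h\in C^\infty(\mathbb T)$. Put $f=h^{\rm dr}/1^{\rm dr}$ and $\Gamma(\theta,\theta')=f(\theta)K(\theta-\theta')$. Then $\omega(\mathsf j[h])=\int\rho\,u\,h$, and

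$$\big\|\,\tilde{\mathsf j}[h]+\mathsf O[\Gamma]+\delta\mathsf r[\Gamma]\,\big\|_\kappa\le C_h|\kappa|$$

The first assertion is the mean current formula of [5], [8], whose finite volume version for spin chains is in [7]. The second is the identity that we need.

*Proof.* We first obtain an identity on $\mathcal V$, then take its expectation, and finally take its fluctuating part.

**Step 1.** The vector field $\mathcal L_m=\sum_jz_j^{m+1}\partial/\partial z_j$ acts on symmetric Laurent polynomials, and so on $\mathcal V_N$. We have

$$\mathcal L_m\log c=\sum_{i<j}\left(z_j^m+(z_j^m-z_i^m)\frac{tz_i}{z_j-tz_i}-\frac{z_j^{m+1}-z_i^{m+1}}{z_j-z_i}\right)$$

On the torus, the part of the summand which is antisymmetric in $z_i,z_j$ equals $\frac12(z_j^m-z_i^m)K(\theta_i-\theta_j)$. The symmetric parts add up to a continuous symmetric function $\Sigma_m$. Differentiating (1.2) and expanding $K$, we find

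$$\mathcal L_m=\sum_yy\,\mathsf q_m(y)+\sum_lt^{|l|}B_{m-l,l}+\Sigma_m \tag{3.2}$$

By (H2), the series converges in norm on each vector of $\mathcal V_N$.

Now apply $\delta$ to (3.2). Since $\mathcal H$ is multiplication by $-\frac12(p_1+p_{-1})$, we have $\delta\Sigma_m=0$ and $\delta\mathcal L_m=\sum_jz_j^m\sin\theta_j$. Summation by parts with (1.3) gives

$$\delta\sum_yy\,\mathsf q_m(y)=\sum_y\mathsf j_m(y),\qquad\delta\sum_{y,y'}\sigma(y-y')\mathsf q_k(y)\mathsf q_l(y')=\sum_yO_{kl}(y)$$

where $O_{kl}=\mathsf j_k(1)\mathsf q_l-\mathsf q_k\mathsf j_l$. These sums are finite on each vector of $\mathcal V$. Multiply by $f_m$ and sum over $m$, noting that $\Gamma_{kl}=f_{k+l}t^{|l|}$. By lemma 9, the quasi-local observable

$$E=\mathsf j[f]-\mathsf q[fv]+\sum_{k,l}\Gamma_{kl}O_{kl}+\delta\mathsf r[\Gamma] \tag{3.3}$$

satisfies $\sum_yE(y)=0$ on $\mathcal V$. Lemma 8 gives $\omega(E)=0$ and $\|E\|_0=0$.

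**Step 2.** The equation $\omega\big(\delta(\mathsf q_k(r)\mathsf q_l)\big)=0$ says that $\omega\big(\mathsf j_k(r+1)\mathsf q_l-\mathsf q_k(r)\mathsf j_l\big)$ is independent of $r$. Letting $r\to\infty$, as in [28], we obtain

$$\omega(O_{kl})=\omega(\mathsf j_k)\omega(\mathsf q_l)-\omega(\mathsf q_k)\omega(\mathsf j_l)$$

By (2.10), the equation $\omega(E)=0$ becomes

$$\omega\big(\mathsf j[\,f+fK\rho-K(f\rho)\,]\big)=\int\rho fv$$

The argument of $\mathsf j$ is $(1-Kn)(f1^{\rm dr})=h$. The right hand side is $\int nh^{\rm dr}v=\int nv^{\rm dr}h=\int\rho uh$. This proves the first assertion.

**Step 3.** In each $O_{kl}$, write both factors as a mean plus a fluctuation. In $\mathfrak H_0$ we may drop constants and translations. Using step 2, we find

$$E=\mathsf j[h]-\mathsf q\big[fv+fK(\rho u)-K(f\rho u)\big]+\mathsf O[\Gamma]+\delta\mathsf r[\Gamma]\qquad\text{in }\mathfrak H_0$$

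Since $\rho u=nv^{\rm dr}$ and $fv^{\rm dr}=uh^{\rm dr}$, the argument of $\mathsf q$ is $(1-Kn)(uh^{\rm dr})=\mathsf Ah$. This proves the second assertion at $\kappa=0$. The squared norm of a quasi-local observable is a smooth, non-negative function of $\kappa$. If it vanishes at $\kappa=0$, it is at most $C\kappa^2$. $\square$

## 4 Fluctuations of the currents

Throughout this section $\xi\in\mathbb R$ is fixed and $T\to\infty$. Unless stated otherwise, equations and error terms refer to $\mathfrak H_\kappa$ with $\kappa=\xi/T$.

### 4.1 Quadratic observables

For a finitely supported function $F$ on $\mathbb Z$, a function $\psi\in C_c^\infty(\mathbb R)$, and quasi-local $A,B$, define

$$\Pi(F;A,B)=\sum_rF(r)\,\widehat A(r)\,\widehat B,\qquad\Pi_T(\psi;A,B)=T^{-1/2}\,\Pi\big(\psi(\cdot/T);A,B\big)$$

**Lemma 10.** Uniformly in $\kappa$, we have

$$\|\Pi(F;A,B)\|_\kappa\le C_{A,B}\,\|F\|_{\ell^2} \tag{4.1}$$

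When $A,B$ are among the observables $\mathsf q_k$, $\mathsf j_k$ and $\tilde{\mathsf j}_k=\tilde{\mathsf j}[z^k]$, the constant grows polynomially in their indices. Moreover $\langle\Pi_T(\psi_1;A_1,B_1),\Pi_T(\psi_2;A_2,B_2)\rangle_{\xi/T}$ tends to

$$\langle A_1,A_2\rangle_0\langle B_1,B_2\rangle_0\int_{\mathbb R}\overline{\psi_1(r)}\,\psi_2(r)\,dr+\langle A_1,B_2\rangle_0\langle B_1,A_2\rangle_0\int_{\mathbb R}e^{\mathrm i\xi r}\,\overline{\psi_1(r)}\,\psi_2(-r)\,dr \tag{4.2}$$

*Proof.* Put $c_{AB}(y)=\omega(A^*;B(y))$. Since all four factors have mean zero, the covariance of $\widehat A_1(r)\widehat B_1$ and $\widehat A_2(y+r')\widehat B_2(y)$ is

$$c_{A_1A_2}(y+r'-r)\,c_{B_1B_2}(y)+c_{A_1B_2}(y-r)\,c_{B_1A_2}(y+r')+\omega\big(B_1^*;A_1^*(r);A_2(y+r');B_2(y)\big)$$

By (2.9), the functions $c_{AB}$ are summable, and the last term is summable over $(y,r,r')$. Young's inequality gives (4.1), and the polynomial growth follows from lemma 3. After rescaling, the last term contributes $O(1/T)$. The first two terms give Riemann sums which converge to (4.2). $\square$

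The derivation $\delta$ acts on $\Pi$ by the Leibniz rule. By (1.3), summation by parts in $\mathfrak H_\kappa$ reads

$$\begin{aligned}\Pi(F;\delta\mathsf q_k,B)&=\Pi\big(F(r)-F(r-1);\,\mathsf j_k,B\big)\\ \Pi(F;A,\delta\mathsf q_l)&=\Pi\big(F(r)-e^{-\mathrm i\kappa}F(r+1);\,A,\mathsf j_l\big)\end{aligned} \tag{4.3}$$

Now let $F(r,\theta,\theta')=\sum_{k,l}F_{kl}(r)z^kz'^l$ belong to $C_c^\infty(\mathbb R\times\mathbb T^2)$. For $X,Y\in\{\mathsf q,\mathsf j,\tilde{\mathsf j}\}$ define

$$\Pi_T^{XY}[F]=\sum_{k,l}\Pi_T(F_{kl};X_k,Y_l)$$

By (4.1), this series converges uniformly in $T\ge1$. Let $F^{\rm dr}$ denote dressing in both $\theta$ and $\theta'$. From (4.2) and (2.10), the limit of $\|\Pi_T^{\mathsf{qq}}[F]\|^2$ is

$$\int_{\mathbb R}dr\iint\chi(\theta)\chi(\theta')\,\overline{F^{\rm dr}(r,\theta,\theta')}\Big(F^{\rm dr}(r,\theta,\theta')+e^{\mathrm i\xi r}F^{\rm dr}(-r,\theta',\theta)\Big) \tag{4.4}$$

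### 4.2 Point splitting

The two factors in $\mathsf O[\Gamma]$ can be moved a macroscopic distance apart, at the cost of a time derivative. For $0<\eta\le1$, let $\sigma_\eta$ be a smooth, odd, non-decreasing function on $\mathbb R$, equal to $\frac12$ on $[\eta,\infty)$.

**Lemma 11.** For $T\ge1/\eta$ there is a quasi-local observable $\Theta[\Gamma]$, linear in $\Gamma$, such that $\|\Theta[\Gamma]\|\le C\sqrt\eta$ and

$$\sqrt T\,\mathsf O[\Gamma]=T\,\delta\Theta[\Gamma]+\big(\Pi_T^{\mathsf{jq}}-\Pi_T^{\mathsf{qj}}\big)[\sigma_\eta'\Gamma]+O(\sqrt\eta)+O_\eta(1/T) \tag{4.5}$$

Only the last constant depends on $\eta$. Furthermore, each $\tilde{\mathsf j}[h]$ is a limit in $\mathfrak H_0$ of vectors $\delta A$ with $A$ quasi-local.

*Proof.* Put $F(r)=\sigma(r)-\sigma_\eta(r/T)$, so that $\|F\|_{\ell^2}^2\le3\eta T$, and define

$$\Theta[\Gamma]=T^{-1/2}\sum_{k,l}\Gamma_{kl}\,\Pi(F;\mathsf q_k,\mathsf q_l)$$

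Up to errors whose $\ell^2$ norms are $O_\eta(T^{-3/2})$, we have

$$\begin{aligned}F(r)-F(r-1)&=\mathbf 1(r=1)-T^{-1}\sigma_\eta'(r/T)\\F(r)-e^{-\mathrm i\kappa}F(r+1)&=-\mathbf 1(r=0)+T^{-1}\sigma_\eta'(r/T)+(1-e^{-\mathrm i\kappa})F(r+1)\end{aligned}$$

Substitute these into (4.3). The two indicator functions produce $\mathsf O[\Gamma]$. By (4.1), the term containing $1-e^{-\mathrm i\kappa}$ contributes $O(\sqrt\eta)$ to $T\delta\Theta[\Gamma]$. This proves (4.5).

Taking $\xi=0$ and $\eta=1$ gives $\mathsf O[\Gamma]=\delta(\sqrt T\,\Theta[\Gamma])+O(T^{-1/2})$ in $\mathfrak H_0$. The last assertion now follows from theorem 1. $\square$

### 4.3 Time evolution of quadratic observables

Let $\mathsf A_1$ and $\mathsf A_2$ denote the operator $\mathsf A$ acting in $\theta$ and $\theta'$ respectively. Write $\Delta=u(\theta)-u(\theta')$. The operator $(\mathsf A_1-\mathsf A_2)\partial_r+\mathrm i\xi\mathsf A_2$ generates the group $\mathcal U_s$ on $C_c^\infty(\mathbb R\times\mathbb T^2)$ given by

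$$(\mathcal U_sF)^{\rm dr}(r,\theta,\theta')=e^{\mathrm is\xi u(\theta')}\,F^{\rm dr}(r+s\Delta,\theta,\theta')$$

**Lemma 12.** Let $F_s(r,\theta,\theta')$ be smooth and compactly supported on $[s_1,s_2]\times\mathbb R\times\mathbb T^2$. Then

$$\int_{s_1}^{s_2}\alpha_{sT}\,\Pi_T^{\tilde{\mathsf j}\mathsf q}[F_s]\,ds=o(1),\qquad\int_{s_1}^{s_2}\alpha_{sT}\,\Pi_T^{\mathsf q\tilde{\mathsf j}}[F_s]\,ds=o(1) \tag{4.6}$$

Consequently, for fixed $F$ and $s\ge0$,

$$\alpha_{sT}\,\Pi_T^{\mathsf{qq}}[F]=\Pi_T^{\mathsf{qq}}[\mathcal U_sF]+o(1) \tag{4.7}$$

*Proof.* Since (4.1) is uniform, we may approximate $F_s$ by a family which is piecewise constant in $s$ and has finitely many Fourier modes. It thus suffices to treat the time integral of $\Pi_T(\psi;\tilde{\mathsf j}_k,\mathsf q_l)$.

Given $\epsilon>0$, lemma 11 provides quasi-local $A,E$ with $\tilde{\mathsf j}_k=\delta A+E$ and $\|E\|_0\le\epsilon$. These do not depend on $T$. We have

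$$\Pi_T(\psi;\tilde{\mathsf j}_k,\mathsf q_l)=\delta\Pi_T(\psi;A,\mathsf q_l)-\Pi_T(\psi;A,\delta\mathsf q_l)+\Pi_T(\psi;E,\mathsf q_l)$$

The time integral of the first term is $O(1/T)$, by (2.12) and (4.1). The second term is $O(1/T)$, by (4.3). By (4.2), the limiting norm of the third is at most $\sqrt2\,\epsilon\,\|\psi\|_{L^2}\|\mathsf q_l\|_0$. Since $\alpha_{sT}$ is unitary and $\epsilon$ is arbitrary, the first statement in (4.6) follows. The second is proved in the same way.

Next, (4.3) gives

$$\begin{aligned}T\delta\Pi_T^{\mathsf{qq}}[F]&=\Pi_T^{\mathsf{jq}}[\partial_rF]+\Pi_T^{\mathsf{qj}}[\mathrm i\xi F-\partial_rF]+O(1/T)\\&=\Pi_T^{\mathsf{qq}}\big[(\mathsf A_1-\mathsf A_2)\partial_rF+\mathrm i\xi\mathsf A_2F\big]+\Pi_T^{\tilde{\mathsf j}\mathsf q}[\partial_rF]+\Pi_T^{\mathsf q\tilde{\mathsf j}}[\mathrm i\xi F-\partial_rF]+O(1/T)\end{aligned}$$

Differentiate $\alpha_{s'T}\Pi_T^{\mathsf{qq}}[\mathcal U_{s-s'}F]$ with respect to $s'$. The terms $\Pi_T^{\mathsf{qq}}$ cancel. Integrating over $0\le s'\le s$ and using (4.6), we obtain (4.7). $\square$

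### 4.4 Calculation of the Onsager matrix

**Theorem 2.** Let $0\le t<1$, and let $w$ be any real trigonometric polynomial with $w_0>0$. For every $\xi\in\mathbb R$ and every smooth function $h_s(\theta)$ on $[0,1]\times\mathbb T$,

$$\lim_{T\to\infty}T\,\Big\|\int_0^1\alpha_{sT}\,\tilde{\mathsf j}[h_s]\,ds\Big\|_{\xi/T}^2=\int_0^1\mathfrak L(h_s)\,ds \tag{4.8}$$

where $\mathfrak L$ is given by (0.3).

*Proof.* **Step 1.** Let $f_s$ and $\Gamma_s$ correspond to $h_s$ as in theorem 1. Put $Y_T=\sqrt T\int_0^1\alpha_{sT}\tilde{\mathsf j}[h_s]\,ds$. For a smooth family $A_s$ of quasi-local observables, (2.12) gives

$$\int_0^1\alpha_{sT}\,T\delta A_s\,ds=\alpha_TA_1-A_0-\int_0^1\alpha_{sT}\,\partial_sA_s\,ds \tag{4.9}$$

Theorem 1, together with (4.9) for $A_s=\mathsf r[\Gamma_s]$, shows that

$$Y_T=-\int_0^1\alpha_{sT}\sqrt T\,\mathsf O[\Gamma_s]\,ds+O(T^{-1/2})$$

Fix $\eta$ and substitute (4.5). By (4.9), the term $T\delta\Theta[\Gamma_s]$ contributes $O(\sqrt\eta)$. In the remaining terms, (4.6) allows us to replace each current by its conserved part. Hence

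$$Y_T=-\int_0^1\alpha_{sT}\,\Pi_T^{\mathsf{qq}}\big[(\mathsf A_1-\mathsf A_2)\sigma_\eta'\Gamma_s\big]\,ds+O(\sqrt\eta)+o(1)$$

By (4.7) and dominated convergence, $Y_T=-\Pi_T^{\mathsf{qq}}[F_\eta]+O(\sqrt\eta)+o(1)$, where

$$F_\eta^{\rm dr}(r,\theta,\theta')=\int_0^1e^{\mathrm is\xi u(\theta')}\,\Delta\,\sigma_\eta'(r+s\Delta)\,\Gamma_s^{\rm dr}(\theta,\theta')\,ds$$

The time evolution has now disappeared. It remains to evaluate (4.4) at $F_\eta$, and to let $\eta\to0$.

**Step 2.** The functions $F_\eta^{\rm dr}$ are bounded by $\sup|\Gamma_s^{\rm dr}|$, have a common compact support, and vanish where $\Delta=0$. As $\eta\to0$, they converge almost everywhere to

$$\operatorname{sgn}(\Delta)\,e^{\mathrm is\xi u(\theta')}\,\Gamma_s^{\rm dr}(\theta,\theta')\qquad\text{if }r=-s\Delta\text{ with }0<s<1$$

and to zero otherwise. At the same point, $e^{\mathrm i\xi r}F_\eta^{\rm dr}(-r,\theta',\theta)$ converges to $-\operatorname{sgn}(\Delta)\,e^{\mathrm is\xi u(\theta')}\,\Gamma_s^{\rm dr}(\theta',\theta)$. Change variables from $r$ to $s$ in (4.4), and symmetrize in $\theta,\theta'$. We obtain

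$$\lim_{T\to\infty}\|Y_T\|^2=\frac12\int_0^1ds\iint\chi(\theta)\chi(\theta')\,|\Delta|\;\big|\Gamma_s^{\rm dr}(\theta,\theta')-\Gamma_s^{\rm dr}(\theta',\theta)\big|^2 \tag{4.10}$$

**Step 3.** The function $\Gamma(\theta,\theta')-\Gamma(\theta',\theta)$ is the kernel of the commutator $[f,K]$. Since $f$ commutes with $n$, dressing it in both variables gives the kernel of

$$(1-Kn)^{-1}\,[f,K]\,(1-nK)^{-1}=\big[f,(1-Kn)^{-1}K\big]$$

This kernel is $\big(f(\theta)-f(\theta')\big)\mathcal K(\theta,\theta')$. Substituting it into (4.10), with $f=h_s^{\rm dr}/1^{\rm dr}$, we obtain (4.8). $\square$

## 5 Transport coefficients

### 5.1 Correlation functions of the local charges

Let $h$ be a trigonometric polynomial, so that $\mathsf q[h]$ is local and $\mathsf j[h]$ is local and bounded. By (1.3), $\alpha_s\mathsf q[h]$ is quasi-local for each $s$. Define

$$S(y,s)=\omega\big(\mathsf q[h]^*;\alpha_s\mathsf q[h](y)\big),\qquad\mathcal J(s)=\sum_y\omega\big(\mathsf j[h]^*;\alpha_s\mathsf j[h](y)\big)$$

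**Theorem 3.** Let $t$ and $w$ be as in theorem 2. The following statements hold as $T\to\infty$.

(a) *Drude weight and diffusion.* The expansion (0.1) holds, with coefficients (0.2) and (0.3). Equivalently,
$$\int_{-T}^T\Big(1-\frac{|s|}T\Big)\big(\mathcal J(s)-\mathfrak D(h)\big)\,ds\longrightarrow\mathfrak L(h)$$
We have $0<\mathfrak L(h)<\infty$ unless $h$ is constant.

(b) *Euler scale and damping.* For every $\xi\in\mathbb R$,
$$T\,\big\|\alpha_T\mathsf q[h]-\mathsf q[e^{\mathrm i\xi\mathsf A}h]\big\|_{\xi/T}^2\longrightarrow\xi^2\int_0^1\mathfrak L\big(e^{\mathrm is\xi\mathsf A}h\big)\,ds$$
In particular,
$$\sum_ye^{\mathrm i\xi y/T}S(y,T)\longrightarrow\int\chi\,e^{\mathrm i\xi u}\,|h^{\rm dr}|^2$$

(c) *Charge transferred across a bond.* If $X_T=\int_0^T\alpha_s\mathsf j[h]\,ds$, then
$$T^{-1}\omega(X_T^*;X_T)\longrightarrow\int\chi\,|u|\,|h^{\rm dr}|^2$$

The statements for two different charges follow by polarization.

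*Proof.* By (1.3), $\alpha_T\mathsf q[h]-\mathsf q[h]=(1-e^{-\mathrm i\kappa})X_T$ in $\mathfrak H_\kappa$. Taking squared norms gives

$$\sum_ye^{\mathrm i\kappa y}\big(2S(y,0)-S(y,T)-S(y,-T)\big)=|1-e^{-\mathrm i\kappa}|^2\,\|X_T\|_\kappa^2 \tag{5.1}$$

(a) Compare the coefficients of $\kappa^2$ in (5.1). Up to a term independent of $T$, the left hand side of (0.1) equals $\|X_T\|_0^2=\int_{-T}^T(T-|s|)\mathcal J(s)\,ds$.

In $\mathfrak H_0$ the vector $\mathsf q[\mathsf Ah]$ is invariant under $\alpha_s$. By lemma 11, $\tilde{\mathsf j}[h]$ is orthogonal to every invariant vector. Therefore

$$\|X_T\|_0^2=T^2\,\|\mathsf q[\mathsf Ah]\|_0^2+\Big\|\int_0^T\alpha_s\tilde{\mathsf j}[h]\,ds\Big\|_0^2$$

The first term is $T^2\mathfrak D(h)$, by (2.10). The second is $T\mathfrak L(h)+o(T)$, by theorem 2 with $\xi=0$.

The function $u$ is real analytic, and it is not constant because $v$ is not. Thus $\Delta\ne0$ almost everywhere. Since $\chi$ and $\mathcal K$ are positive, $\mathfrak L(h)$ vanishes only if $h^{\rm dr}$ is a multiple of $1^{\rm dr}$, that is, only if $h$ is constant.

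(b) Put $h_s=e^{\mathrm i(1-s)\xi\mathsf A}h$. In $\mathfrak H_{\xi/T}$ we have

$$\frac d{ds}\,\alpha_{sT}\mathsf q[h_s]=\alpha_{sT}\Big(T(1-e^{-\mathrm i\xi/T})\,\mathsf j[h_s]-\mathrm i\xi\,\mathsf q[\mathsf Ah_s]\Big)=\mathrm i\xi\,\alpha_{sT}\tilde{\mathsf j}[h_s]+O(1/T)$$

Integrating over $0\le s\le1$ and applying theorem 2 gives the first limit. The second follows by taking the inner product with $\mathsf q[h]$ and using (2.10).

(c) By Fourier inversion,

$$T^{-1}\omega(X_T^*;X_T)=\frac1{2\pi}\int_{-\pi T}^{\pi T}T^{-2}\|X_T\|_{\xi/T}^2\,d\xi$$

By unitarity and (5.1), the integrand is at most $C\min(1,\xi^{-2})$. By (b), it converges to $\xi^{-2}\int\chi\,|e^{\mathrm i\xi u}-1|^2|h^{\rm dr}|^2$. We conclude using $\int_{\mathbb R}\xi^{-2}|e^{\mathrm i\xi u}-1|^2d\xi=2\pi|u|$. $\square$

**Remark 1.** A density may be changed by a local gradient $A-A(1)$, for instance to make it self-adjoint. The current then changes by $\delta A$, and none of the limits above is affected.

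### 5.2 Energy transport at infinite temperature

**Example 1.** Let $w=w_0$ be constant. Then $n=e^{-w_0}$, the density of particles is $n/(1-n)$, and

$$\chi=n,\qquad u=\frac{1-n}{1-nt}\sin\theta,\qquad\mathcal K(\theta,\theta')=\sum_{l\in\mathbb Z}\frac{t^{|l|}\,e^{\mathrm il(\theta-\theta')}}{1-nt^{|l|}}$$

The energy corresponds to $h=-\cos\theta$. Integrating over $(\theta+\theta')/2$ in (0.3), we find

$$\mathfrak D=\frac{n(1-n)^2}{8(1-nt)^4},\qquad\mathfrak L=\frac{8n^2}{3\pi}\Big(\frac{1-n}{1-nt}\Big)^3\int\Big|\sin\frac\theta2\Big|^3\,\mathcal K(\theta,0)^2$$

For the phase model this reduces to $\mathfrak L=32\,n^2(1-n)/9\pi^2$.

## 6 Conclusion

We have shown that the equilibrium transport of the $q$-boson model agrees with generalized hydrodynamics at both the ballistic and the diffusive orders. The integrability of the dynamics entered through the single identity (3.3). It reduces the non-conserved part of every current to a quadratic expression, whose time integral can be evaluated from equal-time correlations alone. Two questions remain beyond the present argument.

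**1.** *Can the Cesàro mean be removed?* Theorem 3 controls the spectral measure of the current near frequency zero. Ordinary convergence of the Green–Kubo integral would also require information at non-zero frequencies.

**2.** *Is there an analogue of (3.3) in models with bound states?* Section 4 uses only clustering and an identity of that form. Our derivation of the identity needs all rapidities to be real, so it does not apply to models such as the XXZ chain, whose Bethe roots form strings.
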